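\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\U{\mathcal{U}}
\def\A{\mathcal{A}}
\def\e{\varepsilon}
\def\vt{\vartheta}
\def\ii{\mathrm{i}}
\def\zz{\mathbf{z}}
\DeclareMathOperator{\re}{Re}

\title[RWRE with a transient skeleton]
{Quenched invariance principle for random walks in i.i.d.\ environments with a transient skeleton}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K37; 60F17}
\keywords{random walk in random environment, quenched invariance principle, partially balanced environment, concentration inequality}

\begin{document}

\begin{abstract}
We study random walks in uniformly elliptic i.i.d.\ environments on $\ZZ^d$ for which $k$ coordinates perform a symmetric random walk, the environment being arbitrary in the other directions. Bolthausen, Sznitman and Zeitouni proved that these walks are diffusive when $k\ge13$, or when $k\ge7$ under a symmetry assumption. We prove a quenched invariance principle with non-degenerate covariance for every $k\ge3$. No symmetry, smallness or ballisticity is assumed. More generally, it suffices that a projection of the walk be a martingale satisfying the trace condition for transience.
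\end{abstract}
\maketitle

\section{Introduction}

Let $\U=\{\pm e_1,\dots,\pm e_d\}$ be the set of unit steps of $\ZZ^d$. Let $\omega=(\omega_z)_{z\in\ZZ^d}$ be a family of independent identically distributed probability vectors on $\U$, with joint law $\mathbf P$. Given $\omega$, the walk $(Z_t)_{t\ge0}$ started at $z$ is the Markov chain whose law $P_z^\omega$ satisfies
$$P_z^\omega(Z_{t+1}-Z_t=h\mid Z_0,\dots,Z_t)=\omega_{Z_t}(h),\qquad h\in\U .$$
The annealed law is $\PP:=\int P_0^\omega\,d\mathbf P(\omega)$. The corresponding expectations are $\mathbf E$, $E_z^\omega$ and $\EE$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbf P)$.

We work under the following hypothesis.

\medskip\noindent{\bf (H)} {\it There are $\kappa>0$, $\gamma>0$ and a non-zero linear map $\Pi:\RR^d\to\RR^k$ such that, almost surely, $\min_h\omega_0(h)\ge\kappa$ and, for every unit vector $y\in\RR^k$,}
\begin{equation}\label{eqH}
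\sum_{h}\omega_0(h)\,\Pi h=0,\qquad
\sum_h\omega_0(h)|\Pi h|^2\ge(2+\gamma)\sum_h\omega_0(h)(y\cdot\Pi h)^2 .
\end{equation}

We call the martingale $(\Pi Z_t)_t$ the \emph{skeleton}. The inequality in \eqref{eqH} is the trace condition used by Peres, Popov and Sousi \cite{PPS} to prove that martingales are transient. There are two main examples.
\begin{itemize}
\item[(a)] For $i=1,2,3$ we have $\omega_z(e_i)=\omega_z(-e_i)=q_ia_z$, where the $q_i>0$ are constants and $a_z$ may be random. Then \eqref{eqH} holds with $\Pi z=(z_i/\sqrt{q_i})_{i\le3}$ and $\gamma=1$.
\item[(b)] For $i\le k$ we have $\omega_z(e_i)=\omega_z(-e_i)$, and these random weights satisfy $\sum_{i\le k}\omega_z(e_i)\ge(2+\gamma)\max_{i\le k}\omega_z(e_i)$.
\end{itemize}
In both cases only uniform ellipticity is required in the remaining directions. For instance, on $\ZZ^4$ one may put weight $1/8$ on each of $\pm e_1,\pm e_2,\pm e_3$, and an independent uniformly elliptic Sinai environment on each line parallel to $e_4$.

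Walks in uniformly elliptic i.i.d.\ environments are expected to be diffusive when $d\ge3$. This is known for balanced environments \cite{Lawler}, under ballisticity conditions \cite{BZ,RS}, and for weak disorder with symmetries \cite{BK,Baur} (see \cite{SZ} for diffusions). A recent preprint \cite{OA} derives a non-zero velocity from directional transience.

Bolthausen, Sznitman and Zeitouni \cite{BSZ} treated a class which needs none of these assumptions: the weights of $\pm e_1,\dots,\pm e_k$ are deterministic and symmetric, and the others are arbitrary. They obtained the law of large numbers for $k\ge5$. They obtained a functional central limit theorem for $k\ge13$, and for $k\ge7$ when the law of the environment is invariant under $z\mapsto-z$. To our knowledge, these two thresholds for diffusivity have not been lowered. Their proof splits the path at the cut times of the two-sided skeleton, and such times do not exist when $k\le4$.

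We prove diffusivity in this class for all $k\ge3$, which is example (a) with $a_z$ constant. The result also covers example (b), where the law of the skeleton depends on the environment.

Our first theorem compares quenched and annealed characteristic functions. For $n\ge2$, let $T_n$ be a geometric variable on $\{1,2,\dots\}$ with mean $n$, independent of everything else. For $\vt:\U\to\RR$, set
$$S_t:=\sum_{j=0}^{t-1}\vt(Z_{j+1}-Z_j).$$

\begin{thm}\label{thm1}
Assume {\rm(H)}. There is $\delta>0$ with the following property. For every $q\ge1$ there is $C_q<\infty$ such that, for all $n\ge2$ and all $\vt:\U\to\RR$,
$$\big\|E_0^\omega[e^{\ii S_{T_n}}]-\EE[e^{\ii S_{T_n}}]\big\|_q\le C_q\Big(|\vt|_\infty+\frac1n\Big)^{\delta}.$$
\end{thm}

From it we derive our main result.

\begin{thm}\label{thm2}
Assume {\rm(H)}. There are a deterministic vector $v$ and a deterministic positive definite matrix $\Sigma$ such that $Z_t/t\to v$ $\PP$-almost surely and, for $\mathbf P$-almost every $\omega$, the processes
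$$\Big(N^{-1/2}\big(Z_{\lfloor Ns\rfloor}-Nsv\big)\Big)_{s\ge0}$$
converge in distribution under $P_0^\omega$, in ${\mathcal D}([0,\infty),\RR^d)$, to a centered Brownian motion with covariance matrix $\Sigma$.
\end{thm}

Skeletons of dimension one or two are not covered, and the conjecture for general i.i.d.\ environments is not addressed here.

One step of our proof resembles an idea of Devulder and P\`ene \cite{DP}, who study a planar walk whose environment is constant on horizontal lines. They separate the displacement caused by the independent layers from the walk's own noise, and compare the two by means of the vertical skeleton alone. Their estimates are therefore uniform in the orientations of the lines. As their skeleton is recurrent, each layer is used many times and the environment dominates. (For related models with oriented lines, see \cite{LTV,BP}.)

We make a similar comparison for a transient skeleton, where the walk's own noise dominates. Proposition \ref{propInf} bounds the fluctuations caused by the environment by the quadratic variation of a quenched martingale, weighted by a Green function bound for the skeleton. That bound is uniform in what happens in the other directions, so it survives any resampling of the environment.

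The proposition only gives a gain for averages over spread-out starting points. To reach a single starting point, we attach short segments to the trajectory at well separated times. The gain from a segment is a power of its length, which outweighs the entropy of its position, and ellipticity lets the walk reach any of its points. The resulting maximum principle bounds the fluctuation by a small multiple of itself plus a polynomially small error.

Two borrowings should be mentioned. Combining a concentration inequality with Green function bounds and an absorption argument is a method of Gloria and Otto \cite{GO} for reversible media. Balancing capacity against entropy is familiar from level-set percolation of the Gaussian free field, see for example \cite{RoSz}.

We end with some notation. Let $\Omega$ be the set of environments in which every $\omega_z$ satisfies the conditions in (H). We normalize $\Pi$ so that $\max_{h\in\U}|\Pi h|=1$, and fix $h_*\in\U$ with $|\Pi h_*|=1$. We write $Kf(z):=\sum_h\omega_z(h)f(z+h)$ and $\nu(f):=\sum_z\nu(z)f(z)$, and $E_\nu^\omega$ refers to the walk with initial law $\nu$. Unless stated otherwise, the constants $c,C\in(0,\infty)$ depend only on $d,\kappa,\gamma$ and $\Pi$.

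\section{Estimate of the influence of the environment}

The next lemma is the only place where \eqref{eqH} is used. Put $\alpha:=\min(\gamma,1)/2$.

\begin{lem}\label{lemG}
There is $b\ge1$ such that $g(z):=(b+|\Pi z|^2)^{-\alpha/2}$ has the following properties, for all $\omega\in\Omega$ and $z,w\in\ZZ^d$. The process $(g(Z_t-w))_t$ is a $P_z^\omega$-supermartingale, and
\begin{equation}\label{eqG}
\sum_{t\ge0}P_z^\omega(Z_t=w)\le Cg(z-w),\qquad E_z^\omega[g(Z_t-w)]\le Ct^{-\alpha/2}\quad(t\ge1).
\end{equation}
\end{lem}

\begin{proof}
Let $f(y):=D^{-\alpha/2}$ with $D:=b+|y|^2$. Its Hessian is
$$-\alpha D^{-\alpha/2-1}\big(I-(2+\alpha)D^{-1}y\otimes y\big).$$
Its third derivatives on the unit ball around $y$ are $O(D^{-\alpha/2-3/2})$, uniformly in $b\ge1$. By Taylor's formula, \eqref{eqH} and $\sum_h\omega_z(h)|\Pi h|^2\ge\kappa$,
$$\sum_h\omega_z(h)f(y+\Pi h)-f(y)\le-\frac{\alpha\kappa}2\Big(1-\frac{2+\alpha}{2+\gamma}\Big)D^{-\alpha/2-1}+CD^{-\alpha/2-3/2}.$$
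For $b$ large enough this is at most $-cf(y)^{1+2/\alpha}$. Thus $g_t:=g(Z_t-w)$ satisfies
$$E_z^\omega[g_{t+1}\mid Z_0,\dots,Z_t]\le g_t-c\,g_t^{1+2/\alpha}.$$
Summing over $t$ gives $c\,g(0)^{1+2/\alpha}\sum_tP_z^\omega(Z_t=w)\le g(z-w)$. By Jensen's inequality, $a_t:=E_z^\omega[g_t]$ satisfies $a_{t+1}\le a_t-ca_t^{1+2/\alpha}$. Hence $a_{t+1}^{-2/\alpha}\ge a_t^{-2/\alpha}+2c/\alpha$, which gives the second bound.
\end{proof}

Fix $n\ge2$ and $\vt:\U\to\RR$, put $\beta:=1-1/n$, and define
$$\boxed{\psi(z):=E_z^\omega[e^{\ii S_{T_n}}],\qquad \varphi:=\EE[e^{\ii S_{T_n}}].}$$
The field $\psi$ is stationary, with mean $\varphi$, and $|\psi|\le1$. Let
$$\xi(z,h):=e^{\ii\vt(h)}\Big(\frac1n+\beta\psi(z+h)\Big)-\psi(z),\qquad \Gamma(z):=\sum_h\omega_z(h)|\xi(z,h)|^2 .$$
Conditioning on the first step gives
\begin{equation}\label{eqFirst}
\sum_h\omega_z(h)\xi(z,h)=0 .
\end{equation}
Consequently, by convexity,
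$$\Gamma=K\big|\tfrac1n+\beta\psi\big|^2-|\psi|^2\le\tfrac1n+\beta K|\psi|^2-|\psi|^2 .$$
A telescoping sum then yields, for all $\omega\in\Omega$ and $z\in\ZZ^d$,
\begin{equation}\label{eqEnergy}
\sum_{t\ge0}\beta^tE_z^\omega[\Gamma(Z_t)]\le1 .
\end{equation}

For a finitely supported probability measure $\nu$ on $\ZZ^d$, set
$$\Psi_\nu(w):=\sum_z\nu(z)g(w-z),\qquad V_\nu:=\sum_{t\ge0}\beta^tE_\nu^\omega[\Psi_\nu(Z_t)\Gamma(Z_t)] .$$

\begin{prop}\label{propInf}
Let $\nu$ be deterministic, and let $\mu$ be a deterministic complex measure with $|\mu(z)|\le\nu(z)$ for all $z$. For every $p\ge2$,
\begin{equation}\label{eqConc}
\|\mu(\psi-\varphi)\|_p\le C\sqrt p\,\big\|V_\nu^{1/2}\big\|_p\le C\big(p\sup\Psi_\nu\big)^{1/2}.
\end{equation}
Moreover, for all $\omega\in\Omega$ and all integers $t_0\ge1$,
\begin{equation}\label{eqLocal}
V_\nu\le\sup\Psi_\nu\sum_{t<t_0}E_\nu^\omega[\Gamma(Z_t)]+Ct_0^{-\alpha/4}.
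\end{equation}
\end{prop}

\begin{proof}
We use the following consequence of \cite[Thm 2]{BBLM}. Let $F$ be a bounded function of independent variables $(\omega_w)_w$. Suppose that changing only the variable $\omega_w$ changes $F(\omega)$ by at most $\Delta_w(\omega)$. Then, with a universal constant $C$,
\begin{equation}\label{eqBBLM}
\|F-\mathbf EF\|_p\le C\sqrt p\,\Big\|\Big(\sum_w\Delta_w^2\Big)^{1/2}\Big\|_p,\qquad p\ge2 .
\end{equation}
This is stated there for finitely many variables. For countably many, apply it conditionally on the variables outside a finite set, and let that set increase, using Kolmogorov's zero-one law. For complex $F$, treat the real and imaginary parts separately.

Let $\omega,\omega'\in\Omega$ differ only at $w$, and mark with a prime the objects attached to $\omega'$. Subtracting the two equations \eqref{eqFirst}, we get
$$(\psi'-\psi)(z)=\beta\sum_h\omega'_z(h)e^{\ii\vt(h)}(\psi'-\psi)(z+h)+{\mathbf 1}_{\{z=w\}}\sum_h\omega'_w(h)\xi(w,h).$$
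We have $|\xi(w,h)|^2\le\Gamma(w)/\kappa$. With $G(z,w):=\sum_t\beta^tP_z^\omega(Z_t=w)$, iteration gives
$$|\psi'(z)-\psi(z)|\le G'(z,w)\sqrt{\Gamma(w)/\kappa}.$$
If $H_w\ge0$ is the hitting time of $w$, then $G(z,w)=E_z^\omega[\beta^{H_w}]\,G(w,w)$. The first factor does not depend on $\omega_w$, and $1\le G(w,w)\le C$ on $\Omega$ by \eqref{eqG}. So $G'(z,w)\le CG(z,w)$.

We may therefore apply \eqref{eqBBLM} to $F=\mu(\psi)$ with $\Delta_w=CG(\nu,w)\sqrt{\Gamma(w)}$, where $G(\nu,w):=\sum_z\nu(z)G(z,w)$. Since $G(\nu,w)\le C\Psi_\nu(w)$ by \eqref{eqG},
$$\sum_w\Delta_w^2\le C\sum_wG(\nu,w)\Psi_\nu(w)\Gamma(w)=CV_\nu .$$
Finally $V_\nu\le\sup\Psi_\nu$ by \eqref{eqEnergy}. This proves \eqref{eqConc}.

For \eqref{eqLocal}, let $\zeta$ be the first time $t\ge t_0$ at which $\Psi_\nu(Z_t)>t_0^{-\alpha/4}$. By Lemma \ref{lemG}, $\Psi_\nu(Z_t)$ is a supermartingale with values in $[0,1]$, whose mean at time $t_0$ is at most $Ct_0^{-\alpha/2}$. Hence $P_\nu^\omega(\zeta<\infty)\le Ct_0^{-\alpha/4}$. By \eqref{eqEnergy}, the times in $[t_0,\zeta)$ contribute at most $t_0^{-\alpha/4}$ to $V_\nu$. By the strong Markov property and \eqref{eqEnergy}, the times $t\ge\zeta$ contribute at most $P_\nu^\omega(\zeta<\infty)$.
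\end{proof}

\section{Proof of Theorem \ref{thm1} (self-averaging)}\label{secSelf}

To a large integer $N$ we associate
$$m:=\lceil\log N\rceil,\qquad r:=\lceil\sqrt m\,\rceil,\qquad L:=\lceil m^{10/\alpha}\rceil,\qquad p:=m(\log m)^2 .$$
The numbers $m$, $r$, $L$, $p$ and $\kappa^{-r}$ are all $N^{o(1)}$, and $N^{1/p}\to1$. Let $\A_N$ be the set of sequences $\zz=(z_1,\dots,z_m)$ in $\ZZ^d$ such that
$$\boxed{|z_1|\le N^2,\qquad|z_{i+1}-z_i|\le L\ \ (i<m),\qquad|\Pi(z_i-z_j)|\ge m^{2/\alpha}\ \ (i\ne j).}$$
For $\zz\in\A_N$, let
$$\nu_\zz:=\frac1{mr}\sum_{i=1}^m\sum_{j=0}^{r-1}\delta_{z_i+jh_*}.$$

\begin{lem}\label{lemA}
As $N\to\infty$:
\begin{enumerate}
\item[(i)] $(4^m\,\#\A_N)^{1/p}$ is bounded;
\item[(ii)] $\eta_N:=p\,\max_{\zz\in\A_N}\sup\Psi_{\nu_\zz}$ tends to $0$;
\item[(iii)] $P_z^\omega\big((Z_L,Z_{2L},\dots,Z_{mL})\notin\A_N\big)\le C/m$ for all $\omega\in\Omega$ and $|z|\le N^2/2$.
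\end{enumerate}
\end{lem}

\begin{proof}
We have $\#\A_N\le(3N^2)^d(3L)^{dm}\le e^{Cm\log m}$, which gives (i).

Let $w\in\ZZ^d$. At most one index $i$ satisfies $|\Pi(w-z_i)|<m^{2/\alpha}/2$. Since $|\Pi h_*|=1$ and $\alpha<1$, for that index we have $\sum_{j<r}g(w-z_i-jh_*)\le Cr^{1-\alpha}$. For all other indices, $g(w-z_i-jh_*)\le Cm^{-2}$. So $\Psi_{\nu_\zz}(w)\le C/(mr^\alpha)$ and $\eta_N\le C(\log m)^2m^{-\alpha/2}$. This is (ii).

In (iii), only the third condition defining $\A_N$ can fail. By the Markov property and \eqref{eqG}, each pair $i<j$ violates it with probability at most $Cm^2L^{-\alpha/2}\le Cm^{-3}$.
\end{proof}

The following maximum principle holds in every environment of $\Omega$.

\begin{lem}\label{lemMax}
Let $N$ be large enough and $\omega\in\Omega$. If $u:\ZZ^d\to[-2,2]$ satisfies $|Ku-u|\le2/N$, then
$$u(0)\le\max_{\zz\in\A_N}\nu_\zz(u)+N^{-1/2}.$$
\end{lem}

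\begin{proof}
Let $a$ be this maximum and $\tau$ the hitting time of $\{u\le a\}$. Call $z$ \emph{favorable} if $u(z+jh_*)\le a$ for some $0\le j<r$. Every sequence in $\A_N$ contains a favorable point. By Lemma \ref{lemA}(iii), a walk started at any $z$ with $|z|\le N$ visits a favorable point within $mL$ steps with probability at least $1/2$. From the first such visit, it enters $\{u\le a\}$ within $r$ more steps with probability at least $\kappa^r$. Repeating these trials, we obtain
$$E_0^\omega[\tau\wedge N]\le2\kappa^{-r}(mL+r)=N^{o(1)}.$$
By optional stopping and Markov's inequality,
\begin{align*}
u(0)&\le E_0^\omega[u(Z_{\tau\wedge N})]+\frac2NE_0^\omega[\tau\wedge N]\\
&\le a+4P_0^\omega(\tau>N)+\frac2NE_0^\omega[\tau\wedge N]\le a+\frac6NE_0^\omega[\tau\wedge N].\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $N:=\lfloor(|\vt|_\infty+1/n)^{-1}\rfloor$. We may assume that $N$ is large, and in particular that $p\ge q$. Put $u:=\psi-\varphi$ and $u_*:=\max_{|z|\le2N^2}|u(z)|$. By stationarity,
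\begin{equation}\label{eqStar}
\|u_*\|_p\le(5N^2)^{d/p}\|u(0)\|_p\le2\|u(0)\|_p .
\end{equation}

The definition of $\xi$ gives
$$\big|\xi(z,h)-(u(z+h)-u(z))\big|\le|\vt|_\infty+2/n\le2/N .$$
By \eqref{eqFirst}, it follows that $|Ku-u|\le2/N$. Since $|u|\le2$, we also get
$$\Gamma(z)\le2\sum_h\omega_z(h)|u(z+h)-u(z)|^2+\frac8{N^2}\le2\big(K|u|^2-|u|^2\big)(z)+\frac CN .$$
We insert this in \eqref{eqLocal} with $t_0=\lceil\sqrt N\,\rceil$. The sum telescopes, so that for every $\zz\in\A_N$,
$$V_{\nu_\zz}\le2u_*^2\sup\Psi_{\nu_\zz}+CN^{-\alpha/8}.$$
By the first inequality in \eqref{eqConc} and by \eqref{eqStar},
\begin{equation}\label{eqOne}
\|\nu_\zz(u)\|_p\le C\sqrt{\eta_N}\,\|u(0)\|_p+C\sqrt p\,N^{-\alpha/16}.
\end{equation}

On the other hand, we can apply Lemma \ref{lemMax} to the real and imaginary parts of $u$ and of $-u$. This gives
$$|u(0)|\le2\max_{\zz\in\A_N}|\nu_\zz(u)|+2N^{-1/2}.$$
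The $L^p$ norm of the maximum is at most $(\#\A_N)^{1/p}\max_\zz\|\nu_\zz(u)\|_p$. Lemma \ref{lemA}(i) and \eqref{eqOne} thus lead to
$$\|u(0)\|_p\le C\sqrt{\eta_N}\,\|u(0)\|_p+C\sqrt p\,N^{-\alpha/16}.$$
As $\eta_N\to0$, the first term on the right can be absorbed in the left hand side. The theorem follows with $\delta=\alpha/17$.
\end{proof}

\section{Proof of Theorem \ref{thm2} (functional limit theorem)}

From now on $n$ is a power of $2$, and constants may also depend on $\mathbf P$ and on a fixed unit vector $\ell\in\RR^d$. We need a rough lower bound on the spread of the walk, which is proved in Section \ref{secSpread}.

\begin{lem}\label{lemSpread}
There is $c>0$ such that, for all large $n$,
$$\inf_{\lambda\in\RR}\EE\big[(\ell\cdot Z_{T_n}-\lambda T_n)^2\big]\ge c\sqrt n .$$
\end{lem}

Let $v_n:=\EE[Z_{T_n}]/n$, so that $|v_n|\le1$, and define
$$X_t:=\ell\cdot(Z_t-Z_0-tv_n),\qquad W:=X_{T_n},\qquad\sigma_n^2:=\EE[W^2].$$
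The steps of $X$ are bounded by $2$, $\EE[W]=0$, and $\sigma_n\ge cn^{1/4}$ for large $n$.

We say that a property holds \emph{with overwhelming probability} (w.o.p.) if the probability that it fails is $O(n^{-a})$ for every $a>0$. By stationarity, a bound on quenched expectations from $0$ which holds w.o.p.\ also holds w.o.p.\ from all starting points $|z|\le n^3$ simultaneously. Put $\e:=\delta/20$.

\begin{lem}\label{lemMom}
With overwhelming probability, for all $|z|\le n^3$,
$$|E_z^\omega[W]|\le\sigma_nn^{-\e},\qquad\big|E_z^\omega[W^2]-\sigma_n^2\big|\le\sigma_n^2n^{-\e},\qquad E_z^\omega\Big[\max_{t\le T_n}X_t^4\Big]\le C\sigma_n^4 .$$
\end{lem}

\begin{proof}
Call a deterministic sequence $\rho=\rho_n\ge\sigma_n$ a \emph{majorant} if $E_0^\omega[W^2]\le\rho^2$ w.o.p. Since $|W|\le2T_n$, the sequence $3n$ is a majorant. We show how to improve any majorant $\rho$.

Suppose that $E_z^\omega[W^2]\le\rho^2$ for all $|z|\le2n^2$. Start the walk at some $|z|\le n^2$, and let $\zeta$ be the first time at which $|X_t|\ge6\rho$. Given $\zeta<T_n$, the variable $T_n-\zeta$ is again geometric with mean $n$. So, by Chebyshev's inequality, on $\{\zeta<T_n,\ \zeta\le n^2\}$ we have $|W-X_\zeta|\le2\rho$ with conditional probability at least $3/4$. Hence
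$$P_z^\omega(\zeta<T_n,\ \zeta\le n^2)\le\tfrac43P_z^\omega(|W|\ge4\rho)\le\tfrac1{12}.$$
As $|X_\zeta|<6\rho+2$, iterating with the strong Markov property gives
$$P_0^\omega\Big(\max_{t<T_n,\ t\le n^2}|X_t|\ge j(6\rho+2)\Big)\le12^{-j},\qquad j\ge1.$$
The expectation of $T_n^4{\mathbf 1}_{\{T_n>n^2\}}$ is bounded. Therefore
\begin{equation}\label{eqFour}
E_0^\omega\Big[\max_{t\le T_n}X_t^4\Big]\le C\rho^4\quad\text{w.o.p.}
\end{equation}
The left hand side never exceeds $Cn^4$, so the same bound holds under $\EE$.

We now apply Theorem \ref{thm1} with $\vt(h)=\theta\,\ell\cdot(h-v_n)$, where $\theta:=\rho^{-1}n^{-\e}$. Here $|\vt|_\infty+1/n\le Cn^{-1/4}$ and $\delta/4=5\e$. By Markov's inequality with $q$ large,
$$\big|E_0^\omega[e^{\ii\theta W}]-\EE[e^{\ii\theta W}]\big|\le n^{-4\e}\quad\text{w.o.p.}$$
Take imaginary and real parts, and use $|\sin y-y|\le|y|^3$, $|\cos y-1+y^2/2|\le y^4$ and \eqref{eqFour}. We find that, w.o.p.,
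\begin{equation}\label{eqTwo}
|E_0^\omega[W]|\le C\rho n^{-2\e},\qquad\big|E_0^\omega[W^2]-\sigma_n^2\big|\le C\rho^2n^{-2\e}.
\end{equation}
In particular $\max(2\sigma_n,\rho n^{-\e/2})$ is a majorant. Starting from $3n$, a bounded number of such improvements shows that $2\sigma_n$ is a majorant. The lemma follows from \eqref{eqFour} and \eqref{eqTwo} with $\rho=2\sigma_n$.
\end{proof}

Let $0=\tau_0<\tau_1<\cdots$ have i.i.d.\ increments distributed as $T_n$, independent of the walk and the environment. If $J$ is an independent geometric variable on $\{1,2,\dots\}$ with integer mean $a$, then $\tau_J$ has the law of $T_{an}$.

\begin{lem}\label{lemVar}
There are a vector $v$ and a positive definite matrix $\Sigma$, not depending on $\ell$, such that $\sigma_n^2/n\to\ell\cdot\Sigma\ell$ and $|v_n-v|=O(n^{-1/2-\e})$.
\end{lem}

\begin{proof}
Let $W_j:=X_{\tau_j}-X_{\tau_{j-1}}$. We have $\PP(\tau_n>n^3)\le ne^{-n}$. Since $|W_j|\le2(\tau_j-\tau_{j-1})$, the Cauchy--Schwarz inequality shows that this event and the exceptional environments of Lemma \ref{lemMom} contribute $O(n^{-1})$ to the moments below. By the Markov property at time $\tau_{j-1}$, uniformly in $j\le n$ and $1\le i<j$,
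$$\EE[W_j]=O(\sigma_nn^{-\e}),\qquad\EE[W_j^2]=\sigma_n^2\big(1+O(n^{-\e})\big),\qquad\EE[W_iW_j]=O(\sigma_n^2n^{-\e}).$$
Let $J$ have mean $2$. The event $\{J>n\}$ is negligible in the same way, so
$$2n\,\ell\cdot(v_{2n}-v_n)=\EE[X_{\tau_J}]=O(\sigma_nn^{-\e}),\qquad\EE[X_{\tau_J}^2]=2\sigma_n^2\big(1+O(n^{-\e})\big).$$
By the first relation, replacing $v_n$ by $v_{2n}$ in $X_{\tau_J}$ changes its $L^2(\PP)$ norm by $O(\sigma_nn^{-\e})$. Thus
$$\frac{\sigma_{2n}^2}{2n}=\frac{\sigma_n^2}n\big(1+O(n^{-\e})\big).$$
The errors are summable over the powers of $2$, and $\sigma_n>0$ for large $n$. Hence $\sigma_n^2/n$ has a finite positive limit. This holds for every $\ell$, and $\sigma_n^2$ is a quadratic form in $\ell$, which defines $\Sigma$. Finally $|v_{2n}-v_n|=O(n^{-1/2-\e})$, which gives $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Since $\PP(T_n\ge n)\ge1/4$, Lemmas \ref{lemMom} and \ref{lemVar} imply $\EE[\max_{t\le n}|Z_t-tv|^4]\le Cn^2$. The Borel--Cantelli lemma gives $Z_t/t\to v$.

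For almost every $\omega$, the bounds of Lemma \ref{lemMom} hold for all large $n$ and all $\ell$ of the form $e_i$ or $(e_i+e_j)/\sqrt2$ with $i\ne j$. Fix such an $\omega$. Given $N$, choose the power of two $n$ for which $M:=N/n$ lies in $[N^\e,2N^\e)$. Then $M\to\infty$ and $\sqrt M\,n^{-\e}\to0$. Define
$$Y_j:=N^{-1/2}\big(Z_{\tau_j}-Z_{\tau_{j-1}}-(\tau_j-\tau_{j-1})v_n\big){\mathbf 1}_{\{\tau_{j-1}\le n^3\}},$$
and let $\mathcal F_j$ be generated by $\tau_1,\dots,\tau_j$ and the path up to time $\tau_j$.

Fix $s>0$. With probability tending to one, the indicators equal $1$ for all $j\le sM$. By Lemmas \ref{lemMom} and \ref{lemVar} and polarization, in $P_0^\omega$-probability,
\begin{gather*}
\sum_{j\le sM}\big|E_0^\omega[Y_j\mid\mathcal F_{j-1}]\big|\le Cs\sqrt M\,n^{-\e}\to0,\qquad
\sum_{j\le sM}E_0^\omega[Y_j\otimes Y_j\mid\mathcal F_{j-1}]\to s\Sigma,\\
\sum_{j\le sM}E_0^\omega\big[|Y_j|^4\mid\mathcal F_{j-1}\big]\le Cs/M\to0 .
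\end{gather*}
These are the drift, covariance and Lyapunov conditions of the martingale functional central limit theorem \cite[Thm VIII.3.33]{JS}. So the process
$$s\mapsto N^{-1/2}\big(Z_{\tau_{\lfloor sM\rfloor}}-\tau_{\lfloor sM\rfloor}v_n\big)$$
converges in distribution under $P_0^\omega$ to a Brownian motion with covariance $\Sigma$.

It remains to return to deterministic times and to the centering $v$. By Doob's inequality, $\tau_{\lfloor sM\rfloor}/N\to s$ in probability, locally uniformly in $s$. Let $a>0$. By the last bound of Lemma \ref{lemMom}, the probability that $Z_t-tv_n$ oscillates by more than $a\sqrt N$ on one of the intervals $[\tau_{j-1},\tau_j]$, $j\le sM$, is at most $Cs/(a^4M)+o(1)$. Finally $\sqrt N|v_n-v|\le C\sqrt M\,n^{-\e}\to0$. Since the limit is continuous, the theorem follows.
\end{proof}

\section{Proof of Lemma \ref{lemSpread}}\label{secSpread}

This section uses only Section 2 and Lemma \ref{lemA}. Here $\vt:\U\to\RR$ is arbitrary, not necessarily small, and all limits as $n\to\infty$ are \emph{uniform in $\vt$}. With the times $\tau_j$ introduced above, put
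$$U_j:=S_{\tau_j}-S_{\tau_{j-1}},\qquad\chi_n(\vt):=\EE[e^{\ii U_2}]=\EE[\psi(Z_{\tau_1})].$$

\begin{lem}\label{lemLate}
For every $j\ge1$, we have $\EE|\psi(Z_{\tau_j})-\chi_n(\vt)|\to0$. For every $h\in\U$, we have $(e^{\ii\vt(h)}-1)\chi_n(\vt)\to0$.
\end{lem}

\begin{proof}
We use the parameters of Section \ref{secSelf} with $N=n$. Define
$$\widehat\psi(z):=\frac1r\sum_{j=0}^{r-1}e^{\ii j\vt(h_*)}\psi(z+jh_*),\qquad\widehat\varphi:=\mathbf E[\widehat\psi(0)],$$
and fix an integer $B\ge1$.

\noindent{\it First step: $\psi$ is close to $\widehat\psi$ along the walk.} By the definitions of $\xi$ and $\Gamma$,
\begin{equation}\label{eqFlat}
\big|e^{\ii\vt(h)}\psi(z+h)-\psi(z)\big|\le\sqrt{\Gamma(z)/\kappa}+2/n .
\end{equation}
For $j<r$, ellipticity gives $\Gamma(z+jh_*)\le\kappa^{1-r}E_z^\omega[\Gamma(Z_j)]$. Hence
$$|\widehat\psi(z)-\psi(z)|\le\frac{2r}n+\kappa^{-r/2}\sum_{j<r}\big(E_z^\omega[\Gamma(Z_j)]\big)^{1/2}.$$
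By \eqref{eqEnergy}, $\sum_{t\le(B+1)n}\EE[\Gamma(Z_t)]\le4^{B+1}$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eqStep1}
\frac1n\sum_{t\le Bn}\EE|\widehat\psi(Z_t)-\psi(Z_t)|\le C_B\,r\kappa^{-r/2}n^{-1/2}\to0 .
\end{equation}

\noindent{\it Second step: $\widehat\psi$ is close to $\widehat\varphi$ along the walk.} Let $\zz\in\A_n$ and $a_1,\dots,a_m\in\{\pm1,\pm\ii\}$. The sum $\frac1m\sum_ia_i(\widehat\psi(z_i)-\widehat\varphi)$ has the form $\mu(\psi-\varphi)$ with $|\mu|\le\nu_\zz$. By \eqref{eqConc}, its $L^p$ norm is at most $C\sqrt{\eta_n}$. Taking the maximum over $\zz$ and the $a_i$, and using Lemma \ref{lemA}(i) and (ii), we get
$$\mathbf E\Big[\max_{\zz\in\A_n}\frac1m\sum_{i=1}^m|\widehat\psi(z_i)-\widehat\varphi|\Big]\le C(4^m\#\A_n)^{1/p}\sqrt{\eta_n}\to0 .$$
By Lemma \ref{lemA}(iii), it follows that $\frac1m\sum_{i=1}^m\EE|\widehat\psi(Z_{t+iL})-\widehat\varphi|\to0$ uniformly in $t\le Bn$. We average over $t$, using $mL=o(n)$, and add \eqref{eqStep1}:
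\begin{equation}\label{eqStep2}
\frac1n\sum_{t\le Bn}\EE|\psi(Z_t)-\widehat\varphi|\to0 .
\end{equation}

\noindent{\it Third step: random times.} Let $\tau$ be $\tau_j$ for some $j\ge1$, or $\tau_1+1$. It is independent of the walk and the environment, its atoms are at most $1/n$, and $\tau/n$ is tight. As $B$ is arbitrary, \eqref{eqStep2} gives $\EE|\psi(Z_\tau)-\widehat\varphi|\to0$. Taking $\tau=\tau_1$ shows that $\widehat\varphi-\chi_n(\vt)\to0$, and the first assertion follows.

Let $H:=Z_{\tau_1+1}-Z_{\tau_1}$. By \eqref{eqEnergy}, $\EE[\Gamma(Z_{\tau_1})]\le2/n$. So \eqref{eqFlat} gives
$$\EE\big|e^{\ii\vt(H)}\psi(Z_{\tau_1+1})-\psi(Z_{\tau_1})\big|\to0 .$$
Both values of $\psi$ may be replaced by $\chi_n(\vt)$. Since $\PP(H=h)\ge\kappa$ for every $h$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemSpread}]
Let $j,j'\ge1$. Conditioning successively at the times $\tau_{j+j'-1},\dots,\tau_j$ and using Lemma \ref{lemLate}, we obtain
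$$\EE\big[e^{\ii(U_{j+1}+\dots+U_{j+j'})}\big]=\chi_n(\vt)^{j'}+o(1).$$
Let $J,J'$ be independent geometric variables with mean $16$. Then $\tau_J$ and $\tau_{J+J'}-\tau_J$ are independent copies of $T_{16n}$. Averaging over $(J,J')$ gives
\begin{equation}\label{eqRenew}
\chi_{16n}(\vt)=\frac{\chi_n(\vt)}{16-15\chi_n(\vt)}+o(1).
\end{equation}

Suppose that $\re\chi_n(\vt)\le1/2$. Since $1-\cos2y\le4(1-\cos y)$, we have $\re\chi_n(\vt/2)\le7/8$. Then \eqref{eqRenew} gives $|\chi_{16n}(\vt/2)|\le8/23+o(1)$. So there is $n_0$ such that, for all $n\ge n_0$ and all $\vt$,
\begin{equation}\label{eqInd}
\re\chi_n(\vt)\le\tfrac12\quad\Longrightarrow\quad\re\chi_{16n}(\vt/2)\le\tfrac12 .
\end{equation}

Now take $\vt(h)=\ell\cdot h-\lambda$. For some $h\in\U$, the number $|e^{\ii\vt(h)}-e^{\ii\vt(-h)}|=2|\sin(\ell\cdot h)|$ is positive, and it does not depend on $\lambda$. By Lemma \ref{lemLate}, $\chi_n(\vt)\to0$ uniformly in $\lambda$. After increasing $n_0$, induction with \eqref{eqInd} gives
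$$\re\chi_{16^jn'}(2^{-j}\vt)\le\tfrac12\qquad\text{for all }n'\ge n_0,\ j\ge0,\ \lambda\in\RR .$$
As $1-\cos y\le y^2/2$, we deduce that $\EE[U_2^2]\ge4^j$ at the scale $n=16^jn'$. Every large power of two has this form with $n_0\le n'<16n_0$. Hence $\EE[U_2^2]\ge c\sqrt n$ for all large $n$, uniformly in $\lambda$.

Finally, write $T_{2n}$ as $\tau_J$ with $J$ of mean $2$. Since $\PP(J=1)\ge\PP(J=2)=1/4$,
$$\EE[S_{T_{2n}}^2]\ge\tfrac14\big(\EE[U_1^2]+\EE[(U_1+U_2)^2]\big)\ge\tfrac18\EE[U_2^2].$$
Because $S_{T_{2n}}=\ell\cdot Z_{T_{2n}}-\lambda T_{2n}$, this proves the lemma.
\end{proof}

\end{document}
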